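\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\flux}{\mathcal{J}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cf}[1]{\mathbf{1}_{\{#1\}}}

\title{Smoluchowski's scaling laws for coagulating particles\\ at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

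\begin{abstract}
We prove the predicted scaling laws for coagulating particles with mass-dependent diffusivity, at fixed density and without a mean-field or kinetic limit. For random walks on $\Z^d$ with jump rate of order $m^{-\mu}$, $\mu\geq0$, and a constant flux of monomers, a translation invariant stationary state exists if and only if $\mu<1$. The probability that a site carries mass larger than $M$ is then of order $M^{-(1-\mu)/3}$ for $d=1$, $M^{-(1-\mu)/2}(\log M)^{1/2}$ for $d=2$, and $M^{-(1-\mu)/2}$ for $d\geq3$. In the absence of a source we find the order of the particle density for all $\mu\geq0$ and all $d$. Finally, for Brownian spheres in three dimensions at a small fixed volume fraction, we show that Smoluchowski's $1/t$ law holds, up to constants, until a bounded number of spheres remains. The proofs carry a time-integrated estimate for the mass flux over from the coagulation equation to the particle system.
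\end{abstract}

\tableofcontents

\section{Introduction}

In 1916 Smoluchowski \cite{Smo} studied spheres which perform Brownian motions and merge on contact. Neglecting the correlations between them, he obtained an equation for the density $f_t(m)$ of clusters of mass $m\in\N$. With a source of monomers of strength $J\geq 0$, it reads
\begin{equation}\label{eq:smol}
\partial_t f_t(m)=\frac12\sum_{k<m}K(k,m-k)f_t(k)f_t(m-k)-f_t(m)\sum_{k\geq1}K(m,k)f_t(k)+J\cf{m=1}.
\end{equation}
In three dimensions $K(m,k)$ is proportional to $(D(m)+D(k))(r(m)+r(k))$, where $D$ is the diffusivity and $r$ the radius. For a kernel of homogeneity $\gamma<1$, the equation suggests two scaling laws. If $J=0$, the typical mass should grow like $t^{1/(1-\gamma)}$. Spheres with the Stokes--Einstein diffusivity have $\gamma=0$, so their number should decay like $1/t$. If $J>0$, a stationary power law $m^{-(3+\gamma)/2}$ should appear. It carries a constant flux of mass towards large sizes and is called the \emph{Kolmogorov spectrum}.

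For the equation, the second law can be studied through the mass flux. The mass which crosses the level $M$ before time $t$ cannot exceed the mass supplied. On the other hand, every merger of two clusters with masses in $(M/2,M]$ contributes to this flux. If $K(m,k)$ is of order $M^\gamma$ for such masses, then
\begin{equation}\label{eq:FV}
\int_0^t M^{1+\gamma}\Big(\sum_{M/2<m\leq M}f_s(m)\Big)^2\rmd s\leq C\Big(\sum_m mf_0(m)+Jt\Big).
\end{equation}
This estimate, summed over dyadic scales, is the main tool with which Ferreira and Vuoksenmaa \cite{FV} construct solutions with a flux of dust from size zero. Related bounds were used for gelation in \cite{Jeon,EMP}. The stationary version is due to Ferreira, Lukkarinen, Nota and Vel\'azquez \cite{FLNV}, who also obtain a matching lower bound.

In this article we ask whether the scaling laws hold for the particles themselves. The known derivations of coagulation equations do not answer this question. They concern mean-field models \cite{Nor,AKLP} or a kinetic limit in which the volume fraction tends to zero \cite{LN,HR,YRH}, and they cover bounded multiples of the mean free time. The scaling laws concern large times and large masses at a fixed density. Moreover, in dimensions one and two they are expected to differ from those of \eqref{eq:smol}.

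The standard model for this question consists of point clusters on $\Z^d$ which jump at rate $m^{-\mu}$ and merge when they meet. Without a source it goes back to Kang and Redner \cite{KR}. With a source and $\mu=0$ it is the model of Takayasu, Nishikawa and Tasaki \cite{TNT}, in continuous time. With a source and $\mu>0$ it describes the growth of mobile islands on a surface. Krapivsky, Mendes and Redner \cite{KMR} predicted that a stationary state exists for $\mu<1$ only. The predicted mass distribution decays like $m^{-(3-\mu)/2}$ for $d\geq3$, has a logarithmic correction for $d=2$, and decays like $m^{-(4-\mu)/3}$ for $d=1$. Connaughton, Rajesh and Zaboronski \cite{CRZ1,CRZ2} argued that, in contrast, the correlation function which carries the flux has the same exponent in every dimension.

The case $\mu=0$ is special, since the positions do not depend on the masses and the system is dual to the voter model. For this case Bramson and Griffeath \cite{BG} found the asymptotic density without a source, and the one-dimensional model with a source is exactly solvable \cite{TNT}. Van den Berg and Kesten \cite{BK} treated, in high dimensions, a model without duality in which the rates are still independent of the mass. For mass-dependent rates the results we know of are one-dimensional and have no source. Konarovskyi \cite{Kon} studied a continuum model with $\mu=1$, and Berger, Procaccia and Sharon \cite{BPS} obtained the growth exponent $1/(2+\mu)$ for a closely related lattice model. To our knowledge, the predictions with a source have been open for every $\mu>0$ and every $d$. The same is true without a source for $\mu>0$ and $d\geq2$, and for Brownian spheres at a fixed volume fraction. We prove all of these laws up to multiplicative constants.

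The first half of the proof is an analogue of \eqref{eq:FV}. The flux is now a two-point function of the system, and is not determined by the densities. We bound it from below by pairing nearby clusters, a device which we borrow from the theory of coalescing random walks \cite{BG}. This shows that mass cannot remain in light clusters for long. For the opposite bound one would like an upper estimate on correlations, and none is available. We use the flux estimate a second time instead. It implies that most units of mass soon belong to heavy clusters, and hence make few jumps. Two units which make few jumps are unlikely to meet, whatever the other particles do, and the exceptional units carry too little mass to matter.

We close with the limits of our results. We do not prove that the stationary state is unique, nor do we identify the constants in the scaling laws. We also do not treat jump rates which grow with the mass.

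\section{Main results}

\subsection{Notation}

The letters $c$ and $C$ denote positive constants whose values may vary. For the lattice model they depend only on $d$ and on the constants in Assumption \ref{ass:D}, unless we say otherwise. We write $a\asymp b$ if $cb\leq a\leq Cb$. Given a real number $M\geq1$, we put $M_j=2^{-j}M$, where $j\geq0$ runs over the integers with $M_j\geq1$. The intervals $(M_j/2,M_j]$ cover all integers in $[1,M]$. Sums over $e$ run over the $2d$ unit vectors of $\Z^d$.

For $M\geq 1$ and $n\geq1$ we define the following functions.
\[
\begin{array}{c|ccc}
 & d=1 & d=2 & d\geq3\\ \hline
\rule{0pt}{2.8ex}\rho(M) & M^{-(1-\mu)/3} & M^{-(1-\mu)/2}\,(\log eM)^{1/2} & M^{-(1-\mu)/2}\\[2pt]
T_0(M) & M^{2+\mu} & M^{1+\mu}\log eM & M^{1+\mu}\\[2pt]
g(n) & n^{1/2} & \log(e+n) & 1
\end{array}
\]
We also put $T(M)=M\rho(M)$. Both $T$ and $T_0$ are increasing bijections of $[1,\infty)$. They will be the times needed to reach the mass $M$ with and without a source.

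\subsection{Definitions and main results}

\begin{assumption}[Jump rates]\label{ass:D}
There are $\mu\geq0$ and $0<c_1\leq c_2<\infty$ such that
\[
c_1m^{-\mu}\leq D(m)\leq c_2m^{-\mu},\qquad m\geq 1.
\]
We put $D(0)=0$.
\end{assumption}

\begin{definition}[Lattice model]\label{def:lattice}
Let $J\in\{0,1\}$. The process $\eta_t\in\N_0^{\Z^d}$ records the mass at each site. At rate $J$ a unit mass is added to each site. At rate $D(\eta_t(x))$ the whole mass at $x$ moves to a uniformly chosen neighbour and is added to the mass there. The contents of an occupied site are called a \emph{cluster}.
\end{definition}

Any other positive strength of the source reduces to $J=1$ by a change of the time unit. Assumption \ref{ass:D} is in force throughout, and the initial law is always translation invariant.

We say that \emph{the typical mass is of order $M(t)$} on a set of times if the following holds. For every $\delta>0$ there is $\Gamma\geq1$ such that, at each of these times, the clusters with mass outside $[M(t)/\Gamma,\Gamma M(t)]$ carry at most a fraction $\delta$ of the expected mass.

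\begin{theorem}[Kolmogorov spectrum]\label{thm:source}
Let $J=1$ and $d\geq1$.
\begin{itemize}
\item[(i)] A translation invariant stationary law exists if and only if $\mu<1$.
\item[(ii)] If $\mu<1$, then for every translation invariant initial law and every $M\geq1$,
\begin{equation}\label{eq:spectrum}
c\rho(M)\leq\liminf_{t\to\infty}\P(\eta_t(0)>M)\leq\limsup_{t\to\infty}\P(\eta_t(0)>M)\leq C\rho(M).
\end{equation}
In particular, $\P(\eta(0)>M)\asymp\rho(M)$ for every translation invariant stationary law.
\item[(iii)] If $\mu<1$ and $\eta_0=0$, then $\P(\eta_t(0)>M)\asymp\rho(M)$ whenever $t\geq CT(M)$. For $t\geq1$ the typical mass is of order $T^{-1}(t)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Constant flux relation]\label{thm:CFR}
Let $J=1$ and $\mu<1$. In every dimension, every translation invariant stationary law satisfies
\[
\sum_e\P\big(\eta(0)>M,\ \eta(e)>M\big)\asymp M^{-(1-\mu)},\qquad M\geq1.
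\]
\end{theorem}

\begin{remark}
The right-hand side is of order $\rho(M)^2$ only for $d\geq3$. It is of order $\rho(M)^2/\log eM$ for $d=2$ and $\rho(M)^3$ for $d=1$. Thus the factorisation behind \eqref{eq:smol} fails at large masses in dimensions one and two. The threshold $\mu<1$ agrees with the condition of \cite{FLNV,FV} for the kernel $m^{-\mu}+k^{-\mu}$.
\end{remark}

\begin{theorem}[Coarsening]\label{thm:coarsening}
Let $J=0$, $\mu\geq0$ and $0<\E\eta_0(0)<\infty$. For $t\geq1$ the typical mass is of order $T_0^{-1}(t)$, and
\[
\P(\eta_t(0)>0)\asymp\frac1{T_0^{-1}(t)}\asymp
\begin{cases}
t^{-1/(2+\mu)},& d=1,\\
(t/\log et)^{-1/(1+\mu)},& d=2,\\
t^{-1/(1+\mu)},& d\geq3.
\end{cases}
\]
Here the constants may also depend on the law of $\eta_0(0)$.
\end{theorem}

Our last result concerns Smoluchowski's original setting.

\begin{definition}[Brownian spheres]\label{def:spheres}
Let $\ell\in\N$ and $0<r_0\leq1/20$. On the torus $(\R/\ell\Z)^3$, start with a ball of mass one centred at each of the $\ell^3$ integer points. A ball of mass $m$ has radius $r(m)=r_0m^{1/3}$. The centres perform independent Brownian motions, with variance $m^{-1/3}$ per coordinate and unit time. Two balls which touch or overlap are replaced by one ball with the sum of their masses, placed at their centre of mass. This is repeated, in any order determined by the configuration, until the balls are disjoint. We denote by $Z_t$ the number of balls at time $t$.
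\end{definition}

\begin{theorem}[Smoluchowski's law]\label{thm:spheres}
With absolute constants, for all $\ell$, all $0<r_0\leq1/20$ and all $t\geq0$,
\[
\E Z_t\asymp 1+\frac{\ell^3}{1+r_0t}.
\]
For $1\leq r_0t\leq\ell^3$ the typical mass is of order $r_0t$, uniformly in $\ell$ and $r_0$.
\end{theorem}

Theorem \ref{thm:source} is proved in Section \ref{sec:source}, apart from the non-existence statement, which is Proposition \ref{prop:nonexistence}. Theorems \ref{thm:CFR}, \ref{thm:coarsening} and \ref{thm:spheres} are proved in Sections \ref{sec:stationary}, \ref{sec:coarsening} and \ref{sec:spheres}, respectively.

\section{Flux estimates for the particle system}\label{sec:flux}

\subsection{Construction and mass balance}

We use the usual graphical construction \cite{Dur}. Each site has a Poisson process of depositions with rate $J$. Each ordered pair of neighbours $(x,y)$ has a Poisson process of attempts with rate $c_2/2d$, marked by independent uniform variables $U\in[0,1]$. At an attempt, the cluster at $x$ moves to $y$ if $c_2U\leq D(\eta(x))$. Over a short time interval, the edges which carry an attempt form a subcritical percolation. Hence $\eta_t(x)$ is finite, and it depends on $\eta_0$ only through a finite set of sites determined by the attempts. In particular, the process is Feller for the product topology. We denote the filtration by $(\F_t)$.

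A \emph{grain} is a unit of mass. Grain $i$ is born at a time $b_i$, which is either zero or the time of its deposition. Its position is $X_i(s)$, and the mass of its cluster is $m_i(s)=\eta_s(X_i(s))$. The function $m_i$ is non-decreasing. The \emph{clock} of the grain is
\[
\tau_i(t)=\int_{b_i}^tD(m_i(s))\,\rmd s.
\]

The families of grains, clusters and pairs of grains that we consider are defined in a translation covariant way. The \emph{intensity} of such a family is its expected number of members per site. It does not matter at which time we locate the members. Indeed, $\E\sum_yF(0,y)=\E\sum_xF(x,0)$ for every non-negative $F$ whose expectation is invariant under simultaneous translation of both arguments.

For $M\geq1$, let
\[
N_t(M)=\E\big[\eta_t(0)\cf{\eta_t(0)\leq M}\big],\qquad
n_t(M)=\E\big[\eta_t(0)\cf{M/2<\eta_t(0)\leq M}\big].
\]
Then $N_t(M)=\sum_jn_t(M_j)$. Consider the grains which either lie in a cluster of mass at most $M$ at time $s$, or are born in $(s,t]$. The \emph{flux} $\flux(M;s,t)$ is the intensity of those among them with $m_i(t)>M$. Since $m_i$ is non-decreasing,
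\begin{equation}\label{eq:balance}
N_t(M)=N_s(M)+J(t-s)-\flux(M;s,t).
\end{equation}
Thus the flux is non-negative and additive in time. Consequently, for $t,h>0$,
\begin{equation}\label{eq:fluxint}
\int_0^t\flux(M;s,s+h)\,\rmd s\leq h\,\flux(M;0,t+h)\leq h\big(N_0(M)+J(t+h)\big).
\end{equation}

\subsection{The motion of two grains}

Let $S$ be the continuous-time simple random walk with jump rate one, started from $z$ under $P_z$. Let $H$ be its hitting time of the origin, and put
\[
R(n)=\sum_{z\in\Z^d}P_z(H\leq n).
\]

\begin{lemma}\label{lem:rw}
There is $c_0\in(0,1]$ such that, for $L\in\N$, $|z|_\infty\leq L$ and $n\geq1$,
\[
P_z(H\leq L^2)\geq q_L:=\frac{c_0L^{2-d}}{g(L^2)},\qquad R(n)\leq\frac{Cn}{g(n)}.
\]
\end{lemma}

\begin{proof}
Let $G_n(z)=\int_0^nP_z(S_u=0)\,\rmd u$. The strong Markov property gives
\[
G_n(z)\leq P_z(H\leq n)\,G_n(0)\leq G_{2n}(z).
\]
By the local central limit theorem, $G_n(0)\asymp g(n)$, and $G_{L^2}(z)\geq cL^{2-d}$ for $|z|_\infty\leq L$. Finally, $\sum_zG_{2n}(z)=2n$.
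\end{proof}

The rest of the system changes the speed of two given grains, but it does not bias their steps. This is all that we shall use about the interaction.

\begin{lemma}\label{lem:timechange}
Let $\sigma\leq t$ be a stopping time, and let $i,j$ be grains born by time $\sigma$ and chosen in an $\F_\sigma$-measurable way. Put
\[
z=X_i(\sigma)-X_j(\sigma),\qquad A_u=\int_\sigma^u\big(D(m_i(s))+D(m_j(s))\big)\rmd s,\qquad \mathcal{E}=\{X_i(t)=X_j(t)\}.
\]
Then, for every $n\geq0$,
\begin{equation}\label{eq:two}
\P\big(\mathcal{E}\cap\{A_t\leq n\}\mid\F_\sigma\big)\leq P_z(H\leq n)\leq\P\big(\mathcal{E}\cup\{A_t<n\}\mid\F_\sigma\big).
\end{equation}
\end{lemma}

\begin{proof}
Until they meet, the two grains never jump simultaneously. The numbers of jumps of $X_i-X_j$ in the $2d$ directions are therefore counting processes without common jumps, each with compensator $A_u/2d$. Stop them at time $t$, or at the meeting time if this is earlier, and continue with an independent walk of rate one. In the time scale $A$ the compensators are deterministic and linear. By Watanabe's characterisation \cite{Bre}, counting processes with this property and no common jumps are independent Poisson processes, independent of the initial $\sigma$-field.

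Hence $X_i(u)-X_j(u)=S_{A_u}$ up to the time at which we stopped, where $S$ has conditional law $P_z$. If $\mathcal E$ occurs, then $H\leq A_t$. If it does not, then $H>A_t$. This gives both inequalities.
\end{proof}

\subsection{The flux controls the density}

Fix $M\geq1$, $L\in\N$ and an interval $I\subset(0,M]$, and put
\begin{equation}\label{eq:h}
h=\frac{L^2M^\mu}{2c_1},\qquad\text{so that}\qquad\frac h{q_L}=CM^\mu L^dg(L^2).
\end{equation}
Consider the clusters with mass in $I$ at time $s$. We say that one of them is \emph{hit} if, by time $s+h$, it has merged with another of them or belongs to a cluster of mass larger than $M$.

\begin{lemma}\label{lem:pairing}
The intensity of the clusters which are hit is at least
\[
\tfrac12q_L\big(\P(\eta_s(0)\in I)-L^{-d}\big).
\]
\end{lemma}

\begin{proof}
Suppose that the cube $\{1,\dots,L\}^d$ contains $\nu$ clusters with mass in $I$ at time $s$. Using the lexicographic order, form at least $(\nu-1)/2$ disjoint pairs of them. Choose one grain in each member of a given pair. If neither member is hit, then the grains do not meet and both masses remain at most $M$. In that case $A_{s+h}\geq2c_1M^{-\mu}h=L^2$.

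By the second inequality in \eqref{eq:two} and Lemma \ref{lem:rw}, at least one member of the pair is hit with conditional probability at least $q_L$. So the expected number of clusters in the cube which are hit is at least $q_L(\E\nu-1)/2$. It remains to divide by $L^d$.
\end{proof}

The following is our substitute for \eqref{eq:FV}.

\begin{proposition}\label{prop:flux}
For all $M\geq1$, $L\in\N$ and $t>0$, with $h$ as in \eqref{eq:h},
\begin{equation}\label{eq:main}
\frac1t\int_0^tn_s(M)\,\rmd s\leq\frac M{L^d}+CM^\mu L^dg(L^2)\,\frac{N_0(M)+J(t+h)}t.
\end{equation}
\end{proposition}

\begin{proof}
Take $I=(M/2,M]$. Each cluster which is hit then carries more than $M/2$ grains across the level $M$. Since $n_s(M)\leq M\P(\eta_s(0)\in I)$, Lemma \ref{lem:pairing} gives
\[
\flux(M;s,s+h)\geq\tfrac14q_L\big(n_s(M)-ML^{-d}\big).
\]
We integrate in $s$ and use \eqref{eq:fluxint} and \eqref{eq:h}.
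\end{proof}

\section{The system with a flux of monomers}\label{sec:source}

In this section $J=1$ and $\mu<1$.

\subsection{Strategy of the proof}

There are three steps.
\begin{itemize}
\item[1.] We choose $L$ in \eqref{eq:main} and sum over dyadic scales. This shows that clusters of mass at most $M$ contain a mass of at most $CT(M)$ per site.
\item[2.] We deduce that most grains have small clocks. Counting pairs of such grains, we find that most of the mass deposited during a time $T(M)$ is still in clusters of mass at most $CM$.
\item[3.] The two bounds together place a mass of order $T(M)$ at scale $M$. This gives the spectrum.
\end{itemize}

We record some properties of the scales. Let $\beta=(2+\mu)/3$ for $d=1$, and $\beta=(1+\mu)/2$ for $d\geq2$. The condition $\mu<1$ is equivalent to $\mu<\beta<1$. Put $\beta'=(1+\beta)/2$. Then
\begin{equation}\label{eq:Tscale}
\lambda^\beta\leq\frac{T(\lambda M)}{T(M)}\leq C\lambda^{\beta'},\qquad\lambda,M\geq1.
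\end{equation}
The next two facts are checked by inserting the definitions for $d=1$, $d=2$ and $d\geq3$:
\begin{align}
M^\mu L^2\leq M^\mu L^dg(L^2)&\leq CT(M)&&\text{if } L\in\N,\ L^d\leq C/\rho(M),\label{eq:Lscale}\\
n_0/g(n_0)&\leq C/\rho(M)&&\text{if } n_0=M^{-\mu}T(M).\label{eq:nscale}
\end{align}

\subsection{The upper bound}

Let $B_t(M)=\E\min(\eta_t(0),M)$. This quantity dominates both $N_t(M)$ and $M\P(\eta_t(0)>M)$.

\begin{proposition}\label{prop:upper}
There is a constant $C_*\geq1$, independent of the initial law, with the following property. For every $M\geq1$,
\begin{equation}\label{eq:B}
B_t(M)\leq C_*T(M)
\end{equation}
for all sufficiently large $t$. If $\eta_0=0$, then \eqref{eq:B} holds for all $t\geq0$.
\end{proposition}

\begin{proof}
Take $L=\lceil\rho(M)^{-1/d}\rceil$ in \eqref{eq:main}. Since $\rho$ is bounded, $L^{-d}\asymp\rho(M)$. By \eqref{eq:Lscale} we have $h\leq CT(M)$, and so
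\[
\frac1t\int_0^tn_s(M)\,\rmd s\leq CT(M)\Big(1+\frac{N_0(M)}t\Big),\qquad t\geq T(M).
\]
Apply this to each $M_j$ and sum, using \eqref{eq:Tscale}. By \eqref{eq:balance} we have $N_t(M)\leq N_s(M)+t$ for $s\leq t$. Hence there is $C_0\geq1$ such that
\[
N_t(M)\leq t+C_0T(M)\Big(1+\frac{N_0(M)}t\Big),\qquad t\geq T(M).
\]
For $t=2C_0T(M)$ the right-hand side equals $\frac12N_0(M)+3C_0T(M)$. The law of the process is translation invariant at all times, so we may iterate. Using \eqref{eq:balance} between the steps, we obtain
\begin{equation}\label{eq:relax}
N_t(M)\leq8C_0T(M)+2^{1-t/(2C_0T(M))}N_0(M),\qquad t\geq0.
\end{equation}

For every integer $m\geq0$,
\[
\min(m,M)\leq\sum_{k\geq0}2^{1-k}m\cf{m\leq2^kM}\leq4M.
\]
Therefore $B_t(M)\leq\sum_k2^{1-k}N_t(2^kM)$ and $\sum_k2^{1-k}N_0(2^kM)\leq4M$. Now insert \eqref{eq:relax}. Its first term contributes at most $CT(M)$, because $\beta'<1$. The contribution of its second term vanishes if $\eta_0=0$. In general it tends to zero as $t\to\infty$, by dominated convergence.
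\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:young}
For every $\delta>0$ there is $\Gamma\geq1$ with the following property. Let $M\geq1$, $t=T(M)$, $K=\Gamma M$ and $s\geq0$. Suppose that \eqref{eq:B} holds throughout the time interval $[s,s+t]$, at the level $K$ and at all the levels $M_j$. Then the grains born in $(s,s+t]$ which satisfy $m_i(s+t)>K$ have intensity at most $\delta t$.
\end{proposition}

\begin{proof}
Restarting the process, we may take $s=0$. We call a grain \emph{new} if $b_i>0$. Let $n_0=tM^{-\mu}\geq1$ and $n=\Lambda n_0$, where $\Lambda\geq\max(1,2c_2)$ will be chosen at the end. We call a grain \emph{slow} if $\tau_i(t)\leq n$, and \emph{fast} otherwise.

\smallskip
\emph{Step 1: fast grains are rare.} The times at which $m_i>M$ contribute at most $c_2n_0\leq n/2$ to the clock. A fast grain therefore satisfies
\[
\int_{b_i}^tD(m_i(u))\cf{m_i(u)\leq M}\,\rmd u>\frac n2.
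\]
Summed over all grains, the left-hand side has expectation per site
\[
\int_0^t\E\big[\eta_u(0)D(\eta_u(0))\cf{\eta_u(0)\leq M}\big]\rmd u\leq Ct\sum_jM_j^{-\mu}T(M_j)\leq Ctn_0.
\]
Here we used \eqref{eq:B}, \eqref{eq:Tscale} and $\beta>\mu$. Let $U$ be the number of fast grains at the origin at time $t$. Markov's inequality gives
\begin{equation}\label{eq:U}
\E U\leq Ct/\Lambda.
\end{equation}

\smallskip
\emph{Step 2: reduction to pairs of slow grains.} Give each new grain the weight $w_i=1$. Give each grain present at $x$ at time zero the weight $w_i=\min(1,K/\eta_0(x))$. An initial cluster of mass $m$ then has weight $\min(m,K)$. Hence every later cluster of mass larger than $K$ has weight at least $K$. The expected weight per site at time $u$ is $B_0(K)+u$.

Among the grains at the origin at time $t$, let $V$ be the number of slow new grains, and let $W\geq V$ be the total weight of the slow grains. The number of new grains there is at most $U+V$. If $\eta_t(0)>K$, then $U+W\geq K$. In this case either $W\geq K/2$, and then $V\leq2VW/K$, or $W<K/2$, and then $V\leq W<U$. The intensity to be estimated is therefore at most
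\begin{equation}\label{eq:split}
2\,\E U+\frac2K\,\E[VW].
\end{equation}

\smallskip
\emph{Step 3: counting the pairs.} The product $VW$ is the sum of $w_i$ over the ordered pairs $(i,j)$ of slow grains at the origin with $j$ new. The pairs with $i=j$ contribute at most $t$ to its expectation. If $i$ is born after $j$, then both grains are new and have weight one, so we may exchange them. Up to a factor two, it thus suffices to consider the pairs with $b_i<b_j$.

We locate such a pair at the birthplace of $j$, and apply the first inequality in \eqref{eq:two} with $\sigma=b_j$. Given $\F_{b_j}$, the probability that both grains are slow and lie in the same cluster at time $t$ is at most $P_z(H\leq2n)$, where $z=X_i(b_j)-X_j(b_j)$. Let $\omega_u(z)$ be the total weight at $z$ at time $u$. The depositions at the origin form a Poisson process of rate one. By the compensation formula,
\[
\E[VW]\leq t+2\int_0^t\sum_z\E[\omega_{u-}(z)]\,P_z(H\leq2n)\,\rmd u\leq t+2t\big(B_0(K)+t\big)R(2n).
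\]
We have $B_0(K)+t\leq CT(K)$. Since $g$ is non-decreasing, Lemma \ref{lem:rw} and \eqref{eq:nscale} give $R(2n)\leq C\Lambda/\rho(M)$. Together with \eqref{eq:U} and \eqref{eq:Tscale}, this bounds \eqref{eq:split} by
\[
t\Big(\frac C\Lambda+\frac2K+C\Lambda\frac{\rho(K)}{\rho(M)}\Big)\leq t\Big(\frac C\Lambda+\frac2\Gamma+C\Lambda\Gamma^{\beta'-1}\Big).
\]
We choose first $\Lambda$ and then $\Gamma$ large enough.
\end{proof}

\subsection{The Kolmogorov spectrum}

\begin{proof}[Proof of Theorem \ref{thm:source} for $\mu<1$]
The upper bounds on $\P(\eta_t(0)>M)$ follow from Proposition \ref{prop:upper}.

For the lower bounds, fix $\lambda$ with $\lambda^\beta=4C_*$, and let $\Gamma$ correspond to $\delta=1/2$ in Proposition \ref{prop:young}. Apply that proposition at the level $\lambda M$, on the time interval of length $T(\lambda M)$ which ends at $t$. It requires \eqref{eq:B} at finitely many levels. So it applies for all large $t$, and for all $t\geq T(\lambda M)$ if $\eta_0=0$. We obtain $N_t(\Gamma\lambda M)\geq T(\lambda M)/2$. On the other hand, \eqref{eq:B} and \eqref{eq:Tscale} give $N_t(M)\leq T(\lambda M)/4$, again for all large $t$, and for all $t$ if $\eta_0=0$. Hence
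\begin{equation}\label{eq:window}
\P\big(M<\eta_t(0)\leq\Gamma\lambda M\big)\geq\frac{T(\lambda M)}{4\Gamma\lambda M}\geq c\rho(M).
\end{equation}
This proves (ii) and the first statement in (iii).

Next let $\eta_0=0$ and $t=T(M)$. All grains are new and $\E\eta_t(0)=t$. Proposition \ref{prop:young} shows that the clusters of mass larger than $\Gamma M$ carry a small fraction of this mass when $\Gamma$ is large. By \eqref{eq:B} and \eqref{eq:Tscale}, those of mass at most $M/\Gamma$ carry a fraction at most $C_*\Gamma^{-\beta}$. This completes the proof of (iii).

Finally, $\rho(M)\to0$ as $M\to\infty$. For $\eta_0=0$ the laws of $\eta_t$ are therefore tight in the product topology. Since the process is Feller, every limit point of their time averages is stationary. It is also translation invariant.
\end{proof}

\section{Properties of the stationary states}\label{sec:stationary}

In this section $J=1$, and $\eta$ has a translation invariant stationary law. Let $\varphi\colon\N_0\to\R$ be bounded, with $\varphi(0)=0$. The generator applied to $\varphi(\eta(0))$ has mean zero. After a translation in the gain term, this reads
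\begin{multline}\label{eq:stat}
\E\big[\varphi(\eta(0)+1)-\varphi(\eta(0))\big]\\
=\frac1{2d}\sum_e\E\Big[D(\eta(0))\big(\varphi(\eta(0))+\varphi(\eta(e))-\varphi(\eta(0)+\eta(e))\big)\Big].
\end{multline}
For $M\in\N$ and $\varphi(m)=\min(m,M)$ we obtain the flux identity
\begin{equation}\label{eq:statflux}
\P(\eta(0)<M)=\frac1{2d}\sum_e\E\big[D(\eta(0))\,\Delta_M(\eta(0),\eta(e))\big],
\end{equation}
where $\Delta_M(m,k)=\min(m,M)+\min(k,M)-\min(m+k,M)$.

\begin{proposition}\label{prop:nonexistence}
If $\mu\geq1$, there is no translation invariant stationary law.
\end{proposition}

\begin{proof}
We have $0\leq\Delta_M(m,k)\leq m\cf{m+k>M}$ and $mD(m)\leq c_2$. As $M\to\infty$, the right-hand side of \eqref{eq:statflux} therefore tends to zero. The left-hand side tends to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CFR}]
The rate per site at which two clusters of mass larger than $M$ merge is
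\[
\kappa(M)=\frac1{4d}\sum_e\E\Big[\big(D(\eta(0))+D(\eta(e))\big)\cf{\eta(0)>M,\ \eta(e)>M}\Big].
\]
It is non-increasing in $M$. Since $\Delta_M(m,k)=M$ for $m,k\geq M$, the identity \eqref{eq:statflux} at the level $\lfloor M\rfloor$ gives $\kappa(M)\leq2/M$. Hence
\[
\sum_e\P\big(M<\min(\eta(0),\eta(e))\leq2M\big)\leq CM^\mu\kappa(M)\leq CM^{\mu-1}.
\]
Summing over the levels $2^kM$, $k\geq0$, proves the upper bound.

Since $D(m)\leq c_2M^{-\mu}$ for $m>M$, the lower bound will follow from $\kappa(M)\geq c/M$. By \eqref{eq:window}, there is an interval $I=(M'/2,M']$ with $2M\leq M'\leq CM$ such that $p:=\P(\eta(0)\in I)\geq c\rho(M)$.

Call an \emph{entry} the formation of a cluster with mass in $I$ from parts of mass at most $M'/2$. Call an \emph{exit} the passage of a cluster with mass in $I$ into a cluster of mass larger than $M'$. A merger of two clusters with masses in $I$ counts as two exits. By \eqref{eq:stat} with $\varphi=\mathbf 1_I$, entries and exits occur at the same rate. Each entry increases the number of clusters of mass larger than $M'/2$, and this number decreases only when two of them merge. By \eqref{eq:stat} with $\varphi=\mathbf 1_{(M'/2,\infty)}$, the rate of entries is thus at most $\kappa(M'/2)\leq\kappa(M)$.

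Now apply Lemma \ref{lem:pairing} at the level $M'$, with $L=\lceil(2/p)^{1/d}\rceil$. Each cluster which is hit makes an exit within time $h$, and distinct clusters make distinct exits. Therefore $h\kappa(M)\geq q_Lp/4$. By \eqref{eq:h} and \eqref{eq:Lscale},
\[
\kappa(M)\geq\frac{c\rho(M)}{T(M)}=\frac cM.\qedhere
\]
\end{proof}

\section{Coarsening in the absence of a source}\label{sec:coarsening}

In this section $J=0$, $\mu\geq0$ is arbitrary, and $\bar m=\E\eta_0(0)\in(0,\infty)$. Constants may depend on the law of $\eta_0(0)$. We use repeatedly that
\begin{equation}\label{eq:T0}
T_0(\lambda M)\geq\lambda^{1+\mu}T_0(M),\qquad\lambda,M\geq1.
\end{equation}
The flux across a level, integrated over all times, is now at most $\bar m$. This forces the mass to leave every bounded range of sizes.

\begin{lemma}\label{lem:leave}
For $M\geq1$ and $t>0$ we have $N_t(M)\leq C(T_0(M)/t)^{1/3}$.
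\end{lemma}

\begin{proof}
We may assume that $t\geq T_0(M)$, since $N_t(M)\leq\bar m$. Let $\theta=(t/T_0(M))^{1/3}$ and $L=\lceil(\theta M)^{1/d}\rceil$. In every dimension, $M^\mu L^dg(L^2)\leq C\theta^2T_0(M)$. Hence \eqref{eq:main} gives
\[
\frac1t\int_0^tn_s(M)\,\rmd s\leq\frac1\theta+\frac{C\theta^2T_0(M)}t\leq C\Big(\frac{T_0(M)}t\Big)^{1/3}.
\]
We apply this to each $M_j$ and sum, using \eqref{eq:T0}. The claim follows because $N_s(M)$ is non-increasing in $s$.
\end{proof}

\begin{proposition}\label{prop:noheavy}
For every $\delta>0$ there is $\Gamma\geq1$ such that, for all $M\geq1$ and $t=T_0(M)$,
\[
\E\big[\eta_t(0)\cf{\eta_t(0)>\Gamma M}\big]\leq\delta.
\]
\end{proposition}

\begin{proof}
Let $\Lambda\geq1$, $n_0=tM^{-\mu}\geq1$ and $s_j=\Lambda2^{j/2}T_0(M_j)$. Call a grain \emph{good} if it starts at a site with $\eta_0\leq\Lambda$ and satisfies $m_i(s_j)>M_j$ for all $j$. Let $V$ be the number of good grains at the origin at time $t$, and let $U=\eta_t(0)-V$. By Lemma \ref{lem:leave},
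\begin{equation}\label{eq:U0}
\E U\leq\E\big[\eta_0(0)\cf{\eta_0(0)>\Lambda}\big]+C\Lambda^{-1/3}\sum_j2^{-j/6}.
\end{equation}
This tends to zero as $\Lambda\to\infty$, uniformly in $M$.

A good grain spends a time at most $s_j$ in clusters with mass in $(M_j/2,M_j]$. By \eqref{eq:T0}, $M_j^{-\mu}T_0(M_j)\leq2^{-j}n_0$. The clock of a good grain therefore satisfies
\[
\tau_i(t)\leq c_2n_0+C\sum_jM_j^{-\mu}s_j\leq C\Lambda n_0=:n,
\]
where we take $C\geq1$. In every dimension $n_0/g(n_0)\leq CM$, so that $R(2n)\leq C\Lambda M$. Locate each pair of good grains at the starting point of its first member, and apply the first inequality in \eqref{eq:two} with $\sigma=0$. This gives
\[
\E V^2\leq\sum_z\E\big[\eta_0(0)\,\eta_0(z)\cf{\eta_0(z)\leq\Lambda}\big]P_z(H\leq2n)\leq\bar m\Lambda R(2n)\leq C\Lambda^2M.
\]
Either $U$ or $V$ is at least half of $\eta_t(0)$. Hence
\[
\eta_t(0)\cf{\eta_t(0)>\Gamma M}\leq2U+\frac{4V^2}{\Gamma M}.
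\]
We take expectations, and choose first $\Lambda$ and then $\Gamma$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coarsening}]
The statement on the typical mass follows from Lemma \ref{lem:leave}, \eqref{eq:T0} and Proposition \ref{prop:noheavy}. Let $p_t=\P(\eta_t(0)>0)$, which is non-increasing in $t$. With $\delta=\bar m/2$, Proposition \ref{prop:noheavy} gives $p_t\geq\bar m/(2\Gamma T_0^{-1}(t))$.

For the upper bound, apply Lemma \ref{lem:pairing} with $I=(0,M]$ and $L=\lceil M^{1/d}\rceil$. Put $b=\bar m+1$, so that $\P(\eta_s(0)\in I)-L^{-d}\geq p_s-b/M$. There is no source, so each cluster which is hit has merged with another cluster. When $k\geq2$ clusters merge, their number drops by $k-1\geq k/2$. Therefore
\[
p_{s+h}-\frac bM\leq\Big(1-\frac{q_L}4\Big)\Big(p_s-\frac bM\Big).
\]
We iterate this $\lceil8/q_L\rceil$ times, which takes a time at most $CT_0(M)$ by \eqref{eq:h}. It follows that $p_s\leq4b/M$ implies $p_{s+CT_0(M)}\leq2b/M$. Starting from $p_0\leq1$ and taking $M=1,2,4,\dots$ in turn, we find that $p_t\leq2b\,2^{-k}$ for $t\geq CT_0(2^k)$. By \eqref{eq:T0}, this gives $p_t\leq C/T_0^{-1}(t)$.
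\end{proof}

\section{Smoluchowski's law for Brownian spheres}\label{sec:spheres}

We turn to the model of Definition \ref{def:spheres}. All constants in this section are absolute. There are two new effects: mergers displace the centres, and a very heavy ball is a very large target.

We write $N_t(M)$ for the expected mass per unit volume in balls of mass at most $M$. The flux is defined as before. The relations \eqref{eq:balance} and \eqref{eq:fluxint} hold with $J=0$ and $N_0(M)\leq1$.

Follow the centre of the ball which contains grain $i$, and lift its path to $\R^3$. It has the form
\[
X_i(t)=x_i+\xi_i(t)+Y_i(t).
\]
Here $x_i$ is the starting point, and $\xi_i$ is a continuous martingale with covariation matrix $\tau_i(t)\,\mathrm{Id}$, where $\tau_i(t)=\int_0^tm_i(s)^{-1/3}\rmd s$. The term $Y_i$ is the sum of the displacements at mergers. When a ball of mass $m$ merges with one of mass $k$, its centre moves by at most
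\[
\frac k{m+k}\big(r(m)+r(k)\big)\leq\frac{2k}{m+k}\,r(m+k)\leq6\big(r(m+k)-r(m)\big),
\]
by the concavity of $r$. Hence
\begin{equation}\label{eq:drift}
|Y_i(t)-Y_i(s)|\leq6\big(r(m_i(t))-r(m_i(s))\big),\qquad s\leq t.
\end{equation}
Until grains $i$ and $j$ join, $\xi_i-\xi_j$ is a continuous martingale with covariation matrix $(\tau_i+\tau_j)\,\mathrm{Id}$. It is therefore a standard Brownian motion run with the clock $\tau_i+\tau_j$, by the Dambis--Dubins--Schwarz theorem \cite{RY}. The same holds for its increments after a given time, conditionally on the past. This replaces Lemma \ref{lem:timechange}.

Let $H_a$ be the hitting time of the closed ball of radius $a$ about the origin, for a standard Brownian motion in $\R^3$ started from $z$ under $P_z$. For $|z|\geq a$, the classical formula for this time is
\[
P_z(H_a\leq u)=\frac a{|z|}\operatorname{erfc}\Big(\frac{|z|-a}{\sqrt{2u}}\Big).
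\]
It gives
\begin{align}
P_z(H_a\leq L^2)&\geq ca/L&&\text{if } a\leq L,\ |z|\leq\sqrt3L,\label{eq:bm1}\\
\sum_{z\in\Z^3\setminus\{0\}}P_z(H_a\leq u)&\leq Cau&&\text{if } u\geq1,\ a\leq16\sqrt u.\label{eq:bm2}
\end{align}
For \eqref{eq:bm2}, note that each term is at most $Ca|z|^{-1}e^{-|z|^2/4u}$.

For $0<L\leq\ell$, the torus can be divided into at most $8\ell^3/L^3$ cubes of side at most $L$. Any family of balls can thus be grouped into disjoint pairs at distance at most $\sqrt3L$, leaving out at most $8\ell^3/L^3$ balls.

\begin{lemma}\label{lem:sphereflux}
If $0<r_0t\leq\ell^3$ and $M>0$, then $N_t(M)\leq C(M/r_0t)^{1/2}$.
\end{lemma}

\begin{proof}
We may assume that $1\leq M\leq r_0t$. Define $L$ by $L^3=(Mr_0t)^{1/2}$, and put $h=L^2M^{1/3}/2$ and $r=r(M)$. Then $r\leq L\leq\ell$. At time $s$, pair the balls with mass in $I=(5M/6,M]$. Their radii are at least $13r/14$.

Suppose that neither member of a given pair passes the level $M$ by time $s+h$. Then they do not merge with each other, so their centres stay at distance larger than $13r/7$. By \eqref{eq:drift}, mergers displace each centre by at most $3r/7$. Their separation at time $s$ plus the increment of $\xi_i-\xi_j$ therefore stays outside the closed ball of radius $r$. Meanwhile the clock $\tau_i+\tau_j$ advances by at least $L^2$. By \eqref{eq:bm1}, at least one member passes the level $M$ with conditional probability at least $cr/L$.

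Let $\tilde n_s(M)$ be the expected mass per unit volume in balls with mass in $I$. We have shown that
\[
\flux(M;s,s+h)\geq\frac{cr}L\Big(\tilde n_s(M)-\frac{8M}{L^3}\Big).
\]
Since $Lh/r=L^3/2r_0$, the bound \eqref{eq:fluxint} yields
\[
\frac1t\int_0^t\tilde n_s(M)\,\rmd s\leq\frac{8M}{L^3}+\frac{CL^3}{r_0t}\leq C\Big(\frac M{r_0t}\Big)^{1/2}.
\]
We sum over the levels $(5/6)^jM\geq1$, and use that $N_s(M)$ is non-increasing in $s$.
\end{proof}

\begin{proposition}\label{prop:sphereheavy}
For every $\delta>0$ there is $\Gamma\geq1$ such that $N_t(\Gamma r_0t)\geq1-\delta$ whenever $1\leq r_0t\leq\ell^3$.
\end{proposition}

\begin{proof}
Put $M=r_0t$ and $n_0=M^{2/3}/r_0\geq1$. For $0<s\leq t$, Lemma \ref{lem:sphereflux} gives
\[
\ell^{-3}\,\E\sum_im_i(s)^{-1/3}\leq(r_0s)^{-1/3}+\sum_{j\geq0}(2^{-j-1}r_0s)^{-1/3}N_s(2^{-j}r_0s)\leq C(r_0s)^{-1/3}.
\]
After integration in $s$ we get $\ell^{-3}\sum_i\E\tau_i(t)\leq Cn_0$. Also, $\E|\xi_i(t)|^2=3\E\tau_i(t)$.

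Let $n=\Lambda n_0$ with $\Lambda\geq1$. Call grain $i$ \emph{good} if $\tau_i(t)\leq n$ and $|\xi_i(t)|^2\leq n$. The expected fraction of grains which are not good is at most $C/\Lambda$. Call a ball at time $t$ \emph{regular} if at least half of its grains are good. The other balls carry an expected fraction at most $C/\Lambda$ of the mass.

We claim that a regular ball of mass $m$ satisfies $r(m)<\sqrt n$. Otherwise $r(m)\geq\sqrt n\geq1$. By \eqref{eq:drift}, all its good grains then start within distance $7r(m)$ of its centre. There are at most $(15r(m))^3=(15r_0)^3m<m/2$ such starting points, since $r_0\leq1/20$. This contradicts regularity.

Now let $K\geq8$, and consider the regular balls with mass in $(K/2,K]$. By the claim, we may assume that $r(K/2)<\sqrt n$, and hence that $12r(K)\leq16\sqrt n$. Such a ball, of mass $m$, contains at least $\frac m2(\frac m2-1)\geq mK/16$ ordered pairs of distinct good grains.

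Let $(i,j)$ be one of these pairs. At the time when the two grains join, $X_i-X_j\in\ell\Z^3$. By \eqref{eq:drift}, the point $x_i-x_j+\xi_i-\xi_j$ then lies within distance $12r(K)$ of $\ell\Z^3$, while $\tau_i+\tau_j\leq2n$. For given $i\neq j$, the probability of this event is at most
\[
\sum_{k\in\Z^3}P_{x_i-x_j+\ell k}\big(H_{12r(K)}\leq2n\big).
\]
As $j\neq i$ and $k$ vary, the starting points are distinct elements of $\Z^3\setminus\{0\}$. By \eqref{eq:bm2}, the expected mass per unit volume in regular balls with mass in $(K/2,K]$ is thus at most
\[
\frac{Cr(K)n}K=C\Lambda\Big(\frac MK\Big)^{2/3}.
\]
Take $\Gamma\geq4$ and sum over $K=2^j\Gamma M$, $j\geq1$. We obtain $1-N_t(\Gamma M)\leq C/\Lambda+C\Lambda\Gamma^{-2/3}$. It remains to choose $\Lambda$ and then $\Gamma$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
Lemma \ref{lem:sphereflux} and Proposition \ref{prop:sphereheavy} give the statement on the typical mass. The proposition also gives $\E Z_t\geq c\ell^3/r_0t$ for $1\leq r_0t\leq\ell^3$. The lower bound at all other times follows, because $Z_t$ is non-increasing and $Z_t\geq1$.

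For the upper bound, fix $1\leq L\leq\ell$ and put $h(m)=L^2m^{1/3}$. We regard a ball as existing from its formation until its next merger. Define
\[
\Psi_u=\sum_{\text{balls at time }u}\frac1{h(m)}\cf{\text{the ball merges during }(u,u+h(m)]},
\]
where $m$ is the mass of the ball. Each ball contributes at most one to the time integral of $\Psi$. Fewer than $Z_s$ mergers take place after time $s$, so $\int_s^\infty\Psi_u\,\rmd u\leq2Z_s$.

At time $u$, at most $\ell^3/L^3$ balls have mass larger than $L^3$. From the others we can form at least $(Z_u-9\ell^3/L^3)/2$ disjoint pairs at distance at most $\sqrt3L$. Consider a pair with masses $m\leq k$. Until one of the two balls merges, they move as independent Brownian motions. Over a time $h(m)$, their difference has variance at least $L^2$ per coordinate. Since $r(k)\leq L$, the bound \eqref{eq:bm1} shows that one of them merges within this time with conditional probability at least $cr(k)/L$. On this event the pair contributes at least $1/h(k)$ to $\Psi_u$. Its expected contribution is therefore at least $cr_0/L^3$.

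Writing $z_t=\ell^{-3}\E Z_t$, which is non-increasing, we conclude that
\[
\frac{cr_0t}{L^3}\Big(z_{s+t}-\frac9{L^3}\Big)\leq z_s,\qquad s,t\geq0.
\]
So there is $C_1$ such that $z_{s+C_1L^3/r_0}\leq9L^{-3}+z_s/16$. Start from $z_0=1$ and take $L=1,2,4,\dots$ in turn. By induction,
\[
z_t\leq18\cdot8^{-j}\qquad\text{whenever }2^j\leq\ell\text{ and }r_0t\geq2C_18^j.
\]
We choose the largest admissible $j\geq0$, or use $z_t\leq1$ if there is none. This gives $z_t\leq C\big(\ell^{-3}+(1+r_0t)^{-1}\big)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKLP} L.~Andreis, W.~K\"onig, H.~Langhammer and R.~I.~A. Patterson. Spatial particle processes with coagulation: Gibbs-measure approach, gelation and Smoluchowski equation. arXiv:2401.06668.

\bibitem{BK} J.~van den Berg and H.~Kesten. Asymptotic density in a coalescing random walk model. \emph{Ann. Probab.} 28 (2000), 303--352.

\bibitem{BPS} N.~Berger, E.~B. Procaccia and D.~Sharon. Preprint on the one-dimensional cluster-cluster model. arXiv, 2025.

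\bibitem{BG} M.~Bramson and D.~Griffeath. Asymptotics for interacting particle systems on $\Z^d$. \emph{Z. Wahrsch. Verw. Gebiete} 53 (1980), 183--196.

\bibitem{Bre} P.~Br\'emaud. \emph{Point Processes and Queues: Martingale Dynamics}. Springer, 1981.

\bibitem{CRZ1} C.~Connaughton, R.~Rajesh and O.~Zaboronski. Breakdown of Kolmogorov scaling in models of cluster aggregation. \emph{Phys. Rev. Lett.} 94 (2005), 194503.

\bibitem{CRZ2} C.~Connaughton, R.~Rajesh and O.~Zaboronski. Constant flux relation for diffusion-limited cluster-cluster aggregation. \emph{Phys. Rev. E} 78 (2008), 041403.

\bibitem{Dur} R.~Durrett. Ten lectures on particle systems. In \emph{Lectures on Probability Theory (Saint-Flour, 1993)}, Lecture Notes in Math. 1608. Springer, 1995.

\bibitem{EMP} M.~Escobedo, S.~Mischler and B.~Perthame. Gelation in coagulation and fragmentation models. \emph{Comm. Math. Phys.} 231 (2002), 157--188.

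\bibitem{FLNV} M.~A. Ferreira, J.~Lukkarinen, A.~Nota and J.~J.~L. Vel\'azquez. Stationary non-equilibrium solutions for coagulation systems. \emph{Arch. Ration. Mech. Anal.} 240 (2021), 809--875.

\bibitem{FV} M.~A. Ferreira and A.~Vuoksenmaa. Smoluchowski coagulation equation with a flux of dust particles. arXiv preprint, December 2024.

\bibitem{HR} A.~Hammond and F.~Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. \emph{Arch. Ration. Mech. Anal.} 185 (2007), 1--67.

\bibitem{Jeon} I.~Jeon. Existence of gelling solutions for coagulation-fragmentation equations. \emph{Comm. Math. Phys.} 194 (1998), 541--567.

\bibitem{KR} K.~Kang and S.~Redner. Fluctuation effects in Smoluchowski reaction kinetics. \emph{Phys. Rev. A} 30 (1984), 2833--2836.

\bibitem{Kon} V.~Konarovskyi. A system of coalescing heavy diffusion particles on the real line. \emph{Ann. Probab.} 45 (2017), 3293--3335.

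\bibitem{KMR} P.~L. Krapivsky, J.~F.~F. Mendes and S.~Redner. Influence of island diffusion on submonolayer epitaxial growth. \emph{Phys. Rev. B} 59 (1999), 15950--15958.

\bibitem{LN} R.~Lang and X.-X. Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad limit. \emph{Z. Wahrsch. Verw. Gebiete} 54 (1980), 227--280.

\bibitem{Nor} J.~R. Norris. Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent. \emph{Ann. Appl. Probab.} 9 (1999), 78--109.

\bibitem{RY} D.~Revuz and M.~Yor. \emph{Continuous Martingales and Brownian Motion}. Third edition, Springer, 1999.

\bibitem{Smo} M.~Smoluchowski. Drei Vortr\"age \"uber Diffusion, Brownsche Molekularbewegung und Koagulation von Kolloidteilchen. \emph{Phys. Z.} 17 (1916), 557--571 and 585--599.

\bibitem{TNT} H.~Takayasu, I.~Nishikawa and H.~Tasaki. Power-law mass distribution of aggregation systems with injection. \emph{Phys. Rev. A} 37 (1988), 3110--3117.

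\bibitem{YRH} M.~R. Yaghouti, F.~Rezakhanlou and A.~Hammond. Coagulation, diffusion and the continuous Smoluchowski equation. \emph{Stochastic Process. Appl.} 119 (2009), 3042--3080.

\end{thebibliography}
\end{document}
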